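\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{facts}[theorem]{Facts}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{convention}[theorem]{\bf Convention}
\newtheorem{notation}[theorem]{\bf Notation}
\newtheorem{construction}[theorem]{\bf Construction}
\newtheorem{openquestions}[theorem]{\bf Open questions}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\hJ}{\widehat{J}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
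\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Subgroups of $p$-groups with trivial multiplier]
{Subgroups of finite $p$-groups with trivial Schur multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schur multiplier, finite $p$-group, balanced presentation,
Nottingham group}
\subjclass[2020]{Primary 20D15, 20C25, 20E18}

\begin{abstract}
In 1976 Wiegold asked for a finite $p$-group which is not a subgroup of any
finite $p$-group with trivial Schur multiplier (Kourovka Notebook,
Problem 5.55). We show that for $p\geq 13$ there is none: every finite
$p$-group embeds in a finite two-generator $p$-group with trivial multiplier.

The main step is the construction of a pro-$p$ group with two generators and
two relations which maps onto the Nottingham group with a kernel of finite
rank. The finite groups are obtained by perturbing its relations.
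\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a finite $p$-group. Its Schur multiplier $H_2(G,\Z)$ is trivial
exactly when $G$ has a pro-$p$ presentation with equally many generators and
relations. This is a severe restriction. By the Golod--Shafarevich inequality
such a group needs at most three generators, and the classical examples, such as
the metacyclic ones, have a very simple structure. Bartholdi and Bush \cite{BB}
found $3$-groups with trivial multiplier and unbounded derived length, by
extending quotients of a Sylow subgroup of $\mathrm{SL}_2(\Z_3)$.

Every finite group embeds in a finite group with trivial multiplier, for
instance in a suitable $\mathrm{SL}_n(q)$. Wiegold \cite[Problem 5.55]{Kou}
asked for a finite $p$-group which does not embed in a finite \emph{$p$-group}
with trivial multiplier. We prove that, for all but at most five primes, no such
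group exists.

\begin{theorem}
\label{theoremA}
Let $p\geq 13$ be a prime. Every finite $p$-group is isomorphic to a subgroup of
a finite two-generator $p$-group with trivial Schur multiplier.
\end{theorem}

We do not settle the problem for $p\leq 11$.

The proof uses the Nottingham group $N$ over $\F_p$, with its congruence
subgroups $N_k$. Leedham-Green and Weiss showed that $N$ contains every finite
$p$-group, see \cite{Cam}, and Ershov \cite{Er} showed that $N$ is finitely
presented for odd $p$. However, two relations do not suffice to define $N$, and
omitting relations produces a kernel through which finite subgroups need not
lift. The work lies in keeping this kernel small. Theorem \ref{theoremA} is
deduced from the following result.

\begin{theorem}
\label{theoremB}
Let $p\geq 13$ be a prime.
\begin{enumerate}
\item There is a pro-$p$ group $\Gamma$ with two generators and two relations,
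and a closed normal subgroup $K$ of finite rank, such that $\Gamma/K\simeq N$.
\item There is a number $r=r(p)$ with the following property. For infinitely many
$k$, some finite $p$-group with two generators and two pro-$p$ relations maps onto
$N/N_k$ with a kernel of rank at most $r$.
\end{enumerate}
\end{theorem}

The paper is arranged as follows.

Section \ref{prelim} fixes notation and states the known results which we use.

In Section \ref{lie} we study a central extension of the graded Lie algebra of
$N$. Avitabile \cite{Av}, continuing work of Caranti \cite{Car}, proved that this
extension is defined by two relations when $p>11$. We include a short proof, and
then find an identity between the two relations, see Lemma \ref{syzygy}.

In Section \ref{extension} we realise the central extension by an explicit group
$\hJ$, which is an extension of $N$ by an elementary abelian group $E$. The
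action of $N$ on $E$ is invisible in the graded Lie algebra of $\hJ$. It is
nevertheless far from trivial, see Lemma \ref{generation}.

Section \ref{cover} is the core of the paper. We take two relations of $\hJ$ and
multiply one of them by a word representing an element of $E$. The identity of
Section \ref{lie} then yields a new relation, whose consequences kill almost all
of $E$. This proves Theorem \ref{theoremB}(1).

In Section \ref{finite} two further perturbations make the group finite, which
proves Theorem \ref{theoremB}(2).

In Section \ref{lifting} we lift finite subgroups through kernels of bounded rank
and prove Theorem \ref{theoremA}.

\section{Preliminaries on pro-$p$ groups}
\label{prelim}

\begin{convention}
Throughout, $p\geq 13$ is a prime, and congruences between integers are taken
modulo $p$. Subgroups of pro-$p$ groups are closed, and generation is
topological. We write $[g,h]=ghg^{-1}h^{-1}$, $G^p$ for the subgroup generated by
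the $p$th powers, $\Phi(G)=G'G^p$, and $\ncl{\ }$ for the normal closure. The
\emph{rank} of $G$ is the supremum of the minimal numbers of generators of its
subgroups; it is subadditive in extensions. The group $G$ is \emph{powerful} if
$G'\leq G^p$.
\end{convention}

\begin{facts}
\label{facts}
\leavevmode
\begin{enumerate}
\item \cite[Chapters 3, 4, 8]{DDMS} A powerful pro-$p$ group with $r$ generators
has rank at most $r$. A pro-$p$ group of finite rank $r$ is finitely presented and
$p$-adic analytic, and has a powerful characteristic subgroup whose index is
bounded in terms of $p$ and $r$.
\item \cite[Chapter 11]{DDMS} A finitely generated pro-$p$ group $G$ has finite
rank if two consecutive dimension subgroups
$D_n=\prod_{ip^j\geq n}\gamma_i(G)^{p^j}$ coincide. In particular this holds if
$\gamma_{p-1}(G)\leq G^p$, since then $D_{p-1}=D_p$.
\item \cite[Lemma 5]{Ro} A $p$-group of automorphisms of a finite abelian
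$p$-group of rank $r$ has rank at most $r(5r-1)/2$.
\item \cite{LN} For finite groups $Q$, one has $|\Aut Q|\to\infty$ as
$|Q|\to\infty$.
\item \cite{Cam} Every finite $p$-group embeds in the Nottingham group over
$\F_p$.
\end{enumerate}
\end{facts}

\subsection{Filtrations}

A \emph{filtration} of a pro-$p$ group $G$ is a chain $G=G_1\geq G_2\geq\cdots$
with trivial intersection and $[G_i,G_j]\leq G_{i+j}$. The sum $\gr G$ of the
groups $\gr_nG=G_n/G_{n+1}$ is then a graded Lie algebra over $\Z_p$.

\begin{notation}
$F$ is the free pro-$p$ group on $a,b$. We give $a$ weight $1$ and $b$ weight
$2$, and let $F_n$ be generated by the commutators in $a,b$ of weight at least
$n$. By the theorem of Magnus, Witt and Lazard \cite{La}, $\gr F$ is the free Lie
algebra over $\Z_p$ on the classes $x,y$ of $a,b$. We set $\ff=\gr F/p\gr F$.

$\Lambda=\F_p[[F]]$ is the algebra of noncommutative power series in $a-1$ and
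$b-1$, and $\Lambda_n$ is the ideal of series of weight at least $n$. Its graded
algebra is $A=\F_p\langle x,y\rangle=\bigoplus A_n$, the enveloping algebra of
$\ff$. Thus $A$ acts on $\ff$ and on its quotients by the adjoint action.
\end{notation}

\begin{remark}
\label{strict}
Suppose that $G$ is filtered and that $\gr G$ is generated by the classes of
$a'\in G_1$ and $b'\in G_2$. By compactness, the homomorphism $F\to G$ with
$a\mapsto a'$, $b\mapsto b'$ maps $F_n$ onto $G_n$ for every $n$. Hence every
element of the kernel of $\gr_nF\to\gr_nG$ is represented by an element of the
kernel of $F\to G$.
\end{remark}

\subsection{The Nottingham group}

\begin{definition}
For a commutative ring $B$, let $J(B)$ be the group of continuous $B$-algebra
automorphisms $g$ of $B[[t]]$ with $g(t)\in t+t^2B[[t]]$. Let $J(B)_n$ consist of
those $g$ with $g(t)=t+\alpha t^{n+1}+\cdots$ for some $\alpha\in B$; the class
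of such a $g$ in $\gr_nJ(B)$ is written $\alpha e_n$. The \emph{Nottingham group}
is $N=J(\F_p)$.
\end{definition}

It is well known that $[e_i,e_j]=(j-i)e_{i+j}$. The Lie algebra $\fw=\gr N$ is
generated by $e_1,e_2$, and we always map $\ff$ onto $\fw$ by
\[
x\mapsto e_1,\qquad y\mapsto 6e_2 .
\]
In this way every $\fw$-module is an $A$-module.

\begin{remark}
\label{wittremark}
(1) If $u\in A_m$, then $ue_k=\pi(k)e_{k+m}$ for all $k$, where $\pi$ is a
polynomial of degree at most $m$.

(2) One has $e_n\in A_{n-j}e_j$ whenever $n\geq j+3$. If $n-j\not\equiv j$, use
$[e_{n-j},e_j]$. Otherwise $e_{n-1}$ and $e_{n-2}$ are obtained in this way, and
one of $[e_1,e_{n-1}]=(n-2)e_n$ and $[e_2,e_{n-2}]=(n-4)e_n$ is nonzero.
\end{remark}

\section{A Lie algebra with two relations}
\label{lie}

\begin{definition}
Let $\fv$ be the graded Lie algebra over $\F_p$ with basis $e_n$ ($n\geq1$) and
$z_n$ ($n\geq 1$, $p\mid n$), where the $z_n$ are central and
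\begin{equation}
\label{bracket}
[e_i,e_j]=(j-i)\bigl(e_{i+j}+(i+1)(j+1)z_{i+j}\bigr).
\end{equation}
We set $z_n=0$ when $p\nmid n$.
\end{definition}

For $p\mid i+j$ the coefficient of $z_{i+j}$ is $2(i^3-i)$, the Virasoro cocycle.
For $p\mid n$ we have $[e_1,e_{n-1}]=-2e_n$ and $[e_2,e_{n-2}]=-4e_n+12z_n$, so
$\fv$ is generated by $e_1,e_2$. In $\gr F$, and likewise in $\ff$, put
\[
v_2=y,\quad v_{i+1}=[x,v_i],\qquad
\rho_5=[v_2,v_3]-v_5,\quad \rho_7=10[v_3,v_4]-v_7 .
\]
The substitution $x\mapsto e_1$, $y\mapsto 6e_2$ sends $v_i$ to $6(i-2)!\,e_i$,
and hence sends $\rho_5,\rho_7$ to zero.

The next result is due to Avitabile \cite{Av}. We prove it in the form which we
need.

\begin{proposition}
\label{presentation}
The Lie algebra $L=\ff/(\rho_5,\rho_7)$ maps isomorphically onto $\fv$.
\end{proposition}

\begin{proof}
In $L$ we have $[y,v_3]=v_5$, $[y,v_4]=v_6$ and $[y,v_5]=\frac9{10}v_7$, so the
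claim holds in degrees up to $7$. Let $n\geq8$, identify $L$ with $\fv$ in degrees
below $n$, and let $\chi$ be a linear functional on $L_n$. By the Jacobi identity,
$z_m$ commutes with every commutator of degree $n-m$. So $\chi$ is determined by
\[
c_i=\chi[e_i,e_{n-i}]=-c_{n-i},\qquad g_1=\chi[e_1,z_{n-1}],\qquad
g_2=\chi[e_2,z_{n-2}].
\]
Here $g_s=0$ unless $n\equiv s$. Note that $[e_1,e_i]$ has no $z$-component. The
Jacobi identities for $(e_1,e_i,e_{n-1-i})$ with $2\leq i\leq n-2$, and for
$(e_2,e_i,e_{n-2-i})$ with $3\leq i\leq n-5$, read
\begin{align*}
(\mathrm A_i)\quad&(i-1)c_{i+1}+(n-i-2)c_i=(n-1-2i)\bigl(c_1+(i+1)(n-i)g_1\bigr),\\
(\mathrm B_i)\quad&(i-2)c_{i+2}+(n-i-4)c_i=(n-2-2i)\bigl(c_2+(i+1)(n-1-i)g_2\bigr).
\end{align*}
For $3\leq m\leq n/2$, the number $c_m$ is determined recursively by
$(\mathrm A_{m-1})$, or by $(\mathrm B_{m-2})$ if $m\equiv2$. Thus $\chi$ is
determined by $c_1,c_2,g_1,g_2$. If $n\equiv0$, this gives $\dim L_n\leq2$, as
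required.

Suppose $n\not\equiv0$. The functional coming from $\fv_n$ has $c_i=n-2i$.
Subtracting a multiple of it, we arrange that $c_1=0$ if $n\not\equiv2$, and that
$c_2=0$ if $n\equiv2$. We must show that $\chi=0$.

\textbf{Case 1.} $n\not\equiv1,2$. From $(\mathrm A_2)$--$(\mathrm A_4)$ we get
$c_3=-(n-4)c_2$ and $c_5=-\binom{n-4}{3}c_2$. Then $(\mathrm B_3)$ becomes
$n(n-2)(n-7)c_2=0$. If $n\equiv7$, then $c_5=-c_2$ and $c_6=c_7=0$, and
$(\mathrm B_5)$ becomes $7c_2=0$. So $c_2=0$ in either event.

\textbf{Case 2.} $n\equiv1$. From $(\mathrm A_2)$--$(\mathrm A_6)$ we get
\[
c_3=3c_2+12g_1,\qquad c_5=10c_2+120g_1,\qquad c_7=21c_2+420g_1 .
\]
Now $(\mathrm B_3)$ gives $c_2=48g_1$ and $(\mathrm B_5)$ gives $c_2=50g_1$. So
$c_2=g_1=0$.

\textbf{Case 3.} $n\equiv2$. This time
\[
c_3=-3c_1,\qquad c_5=-\tfrac{35}{3}c_1,\qquad c_7=-\tfrac{112}{5}c_1 .
\]
Now $(\mathrm B_3)$ gives $5c_1=72g_2$ and $(\mathrm B_5)$ gives
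$217c_1=3600g_2$. Hence $33c_1=0$, and $c_1=g_2=0$.
\end{proof}

The following lemma expresses the rigidity of $\fw$ as a graded Lie algebra. The
quadratic equations in its proof are familiar from the theory of filiform Lie
algebras, see \cite{Mi}.

\begin{lemma}
\label{syzygy}
There are $u_1\in A_7$ and $u_2\in A_5$ such that
\[
u_1\rho_5+u_2\rho_7=0\quad\text{in }\ff,\qquad\qquad
u_2e_7\neq0\quad\text{in }\fw .
\]
\end{lemma}

\begin{proof}
Let $\varepsilon^2=0$ and
$L'=\ff[\varepsilon]/(\rho_5,\ \rho_7-\varepsilon v_7)$. We first show that
$\varepsilon v_{12}=0$ in $L'$. By Proposition \ref{presentation} and Nakayama's
lemma, $v_n$ generates $L'_n$ over $\F_p[\varepsilon]$ for $2\leq n\leq12$. Write
$[v_i,v_{i+1}]=\alpha_iv_{2i+1}$, with $\alpha_2=1$ and
$\alpha_3=(1+\varepsilon)/10$. Reduction modulo $\varepsilon$ shows that
$(\alpha_3,\alpha_4,\alpha_5)$ lies over the point
$(\frac1{10},\frac1{70},\frac1{420})$. For $i+j\leq12$ we have
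$[v_i,v_j]=c_{ij}v_{i+j}$, where
\[
c_{ii}=0,\qquad c_{i,i+1}=\alpha_i,\qquad c_{i,j+1}=c_{ij}-c_{i+1,j}.
\]
The Jacobi identities for $(v_2,v_3,v_4)$, $(v_2,v_4,v_5)$ and $(v_3,v_4,v_5)$
say that
\[
2\alpha_4-3\alpha_3^2+\alpha_3\alpha_4,\quad
6\alpha_4^2-4\alpha_3\alpha_4+(2-\alpha_3-\alpha_4)\alpha_5,\quad
-4\alpha_4^2+3(\alpha_3+\alpha_4)\alpha_5
\]
annihilate $v_9$, $v_{11}$ and $v_{12}$ respectively. So all three annihilate
$v_{12}$. These polynomials vanish at the above point. Their Jacobian matrix
there, with the rows multiplied by $70$, $420$ and $140$, is
\[
\begin{pmatrix}-41&147&0\\-25&-97&792\\1&-15&48\end{pmatrix}.
\]
Its determinant is $-3360=-2^5\cdot3\cdot5\cdot7\neq 0$. Since
$\alpha_3\neq\frac1{10}$, one of the three expressions is a nonzero multiple of
$\varepsilon$. Hence $\varepsilon v_{12}=0$.

Therefore in $\ff[\varepsilon]$ there is a homogeneous equality
\[
\varepsilon v_{12}=(u_1+\varepsilon u_1')\rho_5+
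(u_2+\varepsilon u_2')(\rho_7-\varepsilon v_7).
\]
Its constant term is the required identity. Its $\varepsilon$-term shows that
$v_{12}$ and $-u_2v_7$ have the same image in $\fw$, and this image is
$6\cdot10!\,e_{12}\neq0$.
\end{proof}

\section{An extension of the Nottingham group}
\label{extension}

\subsection{A symbol}

\begin{notation}
Let $\Omega=\F_p[[t]]\,dt$. For $n\geq 1$ put $\omega_n=t^{n-1}dt$ and
$\Omega(n)=\F_p[[t]]\omega_n$. The Cartier operator is
$\Ccal(\sum c_n\omega_n)=\sum c_{pn}\omega_n$. We use its standard properties: it
commutes with $N$, kills exact forms, fixes the forms $\dlog f=df/f$, and
satisfies $\Ccal(h^p\omega)=h\,\Ccal(\omega)$. We put
\[
z_n=\Ccal(\omega_n),\qquad \Omega_n=\Ccal(\Omega(n))=\Omega(\lceil n/p\rceil).
\]
Finally $B=\Z/p^2\Z$ and $J=J(B)$. The group $J$ acts on $\Omega$ through $N$.
\end{notation}

The expression (\ref{eta}) below is the one which occurs in the explicit
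reciprocity law of Br\"uckner and Vostokov, see \cite[Chapter VII]{FV}.

\begin{lemma}
\label{symbol}
There is a bimultiplicative $J$-equivariant map $\{\ ,\ \}$ from pairs of elements
of $1+tB[[t]]$ to $\Omega$, with the following properties.
\begin{enumerate}
\item If $f=1+\alpha t^i+\cdots$ and $g=1+\beta t^j+\cdots$, then
$\{f,g\}\in j\alpha\beta z_{i+j}+\Omega_{i+j+1}$.
\item $\{g,1+ph\}=-\{1+ph,g\}=h\dlog g$, the right side being read modulo $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be a substitution of $\Z_p[[t]]$ with
$\varphi(t)\in t^p+pt\Z_p[[t]]$. For $f,g\in1+t\Z_p[[t]]$ put
$\ell(f)=\frac1p\log(f^p/\varphi f)\in t\Z_p[[t]]$ and
\begin{equation}
\label{eta}
\eta_\varphi(f,g)=\ell(f)\dlog g-\ell(g)\,\tfrac1p\varphi(\dlog f).
\end{equation}
This form has coefficients in $\Z_p$, because $p$ divides $d\varphi(t)$. We define
$\{f,g\}$ by reducing it modulo $p$ and applying $\Ccal$.

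We claim that $\{f,g\}$ does not depend on $\varphi$. Work in $\Q_p[[t]]$, with
all primitives vanishing at $0$, and put $u=\log f$, $v=\log g$,
$\Psi=\int v\,du$. Expanding (\ref{eta}) gives
\[
\int\eta_\varphi=\int u\,dv+\frac{\varphi(\Psi)}{p^2}-\frac{v\,\varphi(u)}{p}.
\]
The derivatives of $u$ and $v$ of positive order are integral. Hence
$\Psi^{(n)}=vu^{(n)}+\Theta_n$ for $n\geq1$, where $\Theta_n$ is integral and
$\Theta_1=0$. If $\varphi'(t)=\varphi(t)+ph$ with $h\in t\Z_p[[t]]$, then Taylor's
formula gives
\[
\int\eta_{\varphi'}-\int\eta_\varphi=\sum_{n\geq1}\frac{(ph)^n}{n!}
\left(\frac{\varphi(\Theta_n)}{p^2}-\frac{\ell(g)\,\varphi(u^{(n)})}{p}\right).
\]
This series is integral, since $p^{n-1}/n!\in\Z_p$ for $n\geq1$ and
$p^{n-2}/n!\in\Z_p$ for $n\geq2$. As $\Ccal$ kills exact forms, the claim follows.
For $\gamma\in J(\Z_p)$ we have
$\gamma\eta_\varphi(f,g)=\eta_{\gamma\varphi\gamma^{-1}}(\gamma f,\gamma g)$, so
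the symbol is equivariant.

Now take $\varphi(t)=t^p$. Modulo $p$ we have $\ell(1+ph)=-h^p$, and therefore
\[
\eta_\varphi(1+ph,g)=-h^p\dlog g,\qquad
\eta_\varphi(g,1+ph)=(hg'/g)^p\,\omega_p .
\]
This gives (2), and shows also that $\{f,g\}$ depends only on $f,g$ modulo $p^2$.
In (1), the first term of (\ref{eta}) begins with $j\alpha\beta\omega_{i+j}$, and
the second involves only the $\omega_n$ with $n\geq j+pi$.
\end{proof}

\subsection{The group $\hJ$ and the module $E$}

For $g\in J$ let $Dg$ be the derivative of the series $g(t)$. The chain rule says
that $D(gh)=Dg\cdot g(Dh)$. So the cup product
\[
c(g,h)=\{Dg,\ g(Dh)\}
\]
is a $2$-cocycle on $J$ with values in $\Omega$. It is an analogue of Bott's
cocycle \cite{Bo} on the diffeomorphism group of the circle.

\begin{definition}
$\hJ$ is the set $\Omega\times J$ with the product
\[
(\omega,g)(\omega',h)=(\omega+g\omega'+c(g,h),\ gh).
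\]
We put $\hJ_n=\Omega_n\times J_n$, and let $E$ be the kernel of $\hJ\to N$.
\end{definition}

\begin{lemma}
\label{grJ}
The $\hJ_n$ form a filtration of $\hJ$, with $\gr_n\hJ=Be_n\oplus\F_pz_n$. The
$z_n$ are central in $\gr\hJ$, and (\ref{bracket}) holds. In particular
$\gr\hJ/p\gr\hJ=\fv$ and $|\gr_n\hJ|=p^{1+\dim\fv_n}$.
\end{lemma}

\begin{proof}
Let $(\omega,g)\in\hJ_i$ and $(\omega',h)\in\hJ_j$, where $g,h$ have classes
$\alpha e_i,\beta e_j$. By Lemma \ref{symbol}(1),
\[
c(g,h)\in j(i+1)(j+1)\alpha\beta z_{i+j}+\Omega_{i+j+1}.
\]
Also $(g-1)\Omega_n\subseteq\Omega_{n+pi}$. Hence the $\hJ_n$ are subgroups with
the stated quotients. The commutator of our two elements is $(\zeta,\kappa)$,
where $\kappa=[g,h]\in J_{i+j}$ and
\[
\zeta=\omega+g\omega'+c(g,h)-\kappa\bigl(\omega'+h\omega+c(h,g)\bigr)-c(\kappa,hg).
\]
Modulo $\Omega_{i+j+1}$ this is
$c(g,h)-c(h,g)=(j-i)(i+1)(j+1)\alpha\beta z_{i+j}$.
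\end{proof}

The elements of $E$ are the pairs $(\omega,h_\xi)$, where $h_\xi(t)=t+p\xi$ and
$\xi\in t^2\F_p[[t]]$. By Lemma \ref{symbol}(2) the cocycle $c$ vanishes on the
$h_\xi$. So $E$ is elementary abelian, and is an $N$-module. We filter it by
\[
E(n)=\{(\omega,h_\xi):\omega\in\Omega(n),\ \xi\in t^{n+1}\F_p[[t]]\}.
\]
This is \emph{not} the filtration induced from $\hJ$; we have only
\begin{equation}
\label{compare}
E\cap\hJ_{pn}\leq E(n)\leq\hJ_n .
\end{equation}
The space $\gr_nE=E(n)/E(n+1)$ has basis $\omega_n,f_n$, where $f_n$ is the class
of $(0,h_{t^{n+1}})$.

\begin{lemma}
\label{action}
One has $(g-1)E(n)\subseteq E(n+i)$ for $g\in N_i$. The resulting action of $\fw$
on $\gr E$ is
\[
e_i\,\omega_n=(n+i)\,\omega_{n+i},\qquad
e_if_n=(n-i)f_{n+i}+2i(i+1)(n+1)\,\omega_{n+i}.
\]
\end{lemma}

\begin{proof}
The assertions about $\Omega$ are clear. Let $g\in J_i$ have class $\alpha e_i$,
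and let $\xi=t^{n+1}+\cdots$. Then $gh_\xi g^{-1}=h_{\xi_1}$ with
$\xi_1=\xi+\alpha(n-i)t^{n+i+1}+\cdots$. Conjugation by $(0,g)$ takes $(0,h_\xi)$
to $(\zeta,h_{\xi_1})$, where, by Lemma \ref{symbol}(2),
\[
\zeta=c(g,h_\xi)-c(h_{\xi_1},g)=\bigl(g(\xi')+\xi_1'\bigr)\dlog Dg .
\]
The two factors begin with $2(n+1)t^n$ and $\alpha i(i+1)\omega_i$.
\end{proof}

\begin{lemma}
\label{generation}
Suppose that $\theta\in\gr_jE$ has a nonzero $f_j$-coefficient. Then
$A_{n-j}\theta=\gr_nE$ for all $n\geq j+p+4$.
\end{lemma}

\begin{proof}
By Remark \ref{wittremark}(2), for every $n\geq j+3$ the module $A\theta$ contains
an element $f_n+\beta_n\omega_n$. Choose $m\equiv0$ with $j+5\leq m\leq j+p+4$.
Then
\[
e_1(f_{m-1}+\beta_{m-1}\omega_{m-1})=-2f_m,\qquad
e_2(f_{m-2}+\beta_{m-2}\omega_{m-2})=-4f_m-12\omega_m .
\]
So $\omega_m\in A\theta$. The same argument applies to all larger multiples of
$p$. For the other $n>m$ we use $e_{n-m}\omega_m=n\omega_n$.
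\end{proof}

\section{A cover of the Nottingham group with two relations}
\label{cover}

\subsection{Computations with long commutators}

\begin{notation}
Fix $\psi:F\to\hJ$ such that $\psi(a)\in\hJ_1$ and $\psi(b)\in\hJ_2$ have classes
$e_1$ and $6e_2$. By Lemma \ref{grJ} these classes generate $\gr\hJ$. So Remark
\ref{strict} applies both to $\psi$ and to the composite $F\to N$. Put
\[
M=\ker\psi,\quad R=\ker(F\to N),\quad H=R\cap F_7,\quad
R(n)=F_n\cap\psi^{-1}(E(n)).
\]
Thus $R/M\simeq E$ and $\Phi(R)\leq M$. By (\ref{compare}), $\psi$ maps $R(n)$
onto $E(n)$.

For a word $w=x_1\cdots x_m$ in $x,y$ and an element $g\in F$, write
\[
w\circ g=[a_1,[a_2,\ldots[a_m,g]\ldots]],
\]
where $a_i=a$ if $x_i=x$, and $a_i=b$ if $x_i=y$. For homogeneous
$u=\sum n_ww\in A$, with $0\leq n_w<p$, let $u\circ g$ be the product of the
$(w\circ g)^{n_w}$ in a fixed order. If $u\in A_m$ and $g\in R(n)$, then
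$u\circ g\in R(n+m)$, and this operation induces the action of $u$ on $\gr E$.

The elements $\rho_5,\rho_7$ vanish in $\gr\hJ$. So they are the classes of
elements $s_1\in M\cap F_5$ and $s_2\in M\cap F_7$. For $n\geq 7$ put
\[
S(n)=\ncl{\,w\circ s_1\ (\deg w\geq n-5),\ \ w\circ s_2\ (\deg w\geq n-7)\,}
\leq M\cap F_n .
\]
\end{notation}

\begin{lemma}
\label{rewriting}
Let $u_1,u_2$ be as in Lemma \ref{syzygy}. Then
\begin{enumerate}
\item $M\cap F_n\leq S(n)H^p$ for all $n\geq7$;
\item $(u_1\circ s_1)(u_2\circ s_2)\in S(13)H^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the ideal of $\gr F$ generated by $\rho_5,\rho_7$, and let $\fr_n$ be
the kernel of $\gr_nF\to\gr_nN$. The elements of $I_n$ are represented in $S(n)$,
and those of $\fr_n$ in $R\cap F_n$.

By Proposition \ref{presentation}, the $\Z_p$-module $\gr_nF/I_n$ is generated by
$\dim\fv_n$ elements. Hence so is its submodule $\fr_n/I_n$, which has index $p$.
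Thus $I_n+p\fr_n$ has index at most $p^{1+\dim\fv_n}$ in $\gr_nF$. It lies in the
kernel of the surjection $\gr_nF\to\gr_n\hJ$, so by Lemma \ref{grJ} it equals this
kernel. Since $S(n)$ and $H^p$ lie in $M$, we obtain
\[
M\cap F_n\leq S(n)H^p(M\cap F_{n+1}).
\]
Iteration and compactness give (1).

The element $s$ in (2) lies in $M\cap F_{12}$. By Lemma \ref{syzygy} its class is
$p\tau$ for some $\tau\in\gr_{12}F$. As $p\tau$ vanishes in
$\gr_{12}\hJ\simeq\Z/p^2\Z$, we have $\tau\in\fr_{12}$. Therefore
$s\in(M\cap F_{13})H^p$, and (1) applies.
\end{proof}

\begin{construction}
\label{construction}
Let $d=p+7$, and choose $\delta\in R(d)$ with class $f_d$ in $\gr_dE$. Put
\[
r_1=s_1,\qquad r_2=s_2\delta,\qquad U=\ncl{r_1,r_2},\qquad
\Gamma=F/U,\qquad K=R/U .
\]
Then $\Gamma/K\simeq N$, and the classes of $r_1,r_2$ in $\gr F$ are
$\rho_5,\rho_7$. We also put $j=d+5$ and $\theta=u_2f_d\in\gr_jE$. Since
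$d\equiv7$ and $u_2e_7\neq0$, the $f_j$-coefficient of $\theta$ is nonzero.
\end{construction}

\subsection{The rank of the kernel}

\begin{proof}[Proof of Theorem \ref{theoremB}(1)]
We show that $K$ has finite rank. Let $T=UH^p$, a normal subgroup of $F$. Modulo
$U$ we have $s_1=1$ and $s_2=\delta^{-1}$, so $S(n)\leq R(n+p)U$. Lemma
\ref{rewriting} now gives
\begin{equation}
\label{gain}
M\cap F_n\leq R(n+p)T\quad(n\geq7),\qquad\qquad
u_2\circ\delta^{-1}\in R(j+1)T .
\end{equation}
By the first inclusion, for $n\geq7$ there is a natural surjection
\[
\gr_nE=R(n)\big/(R(n)\cap M)R(n+1)\longrightarrow R(n)T/R(n+1)T .
\]
The kernels of these maps form an $A$-submodule of $\gr E$. It contains $\theta$,
by the second part of (\ref{gain}). By Lemma \ref{generation} it contains
$\gr_nE$ for all $n\geq j+p+4=2p+16$. As the $R(n)$ have trivial intersection,
$R(2p+16)\leq T$. Using (\ref{compare}) and (\ref{gain}), we deduce that
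\begin{equation}
\label{killed}
R\cap F_{p(2p+16)}\leq T,\qquad\qquad M\cap F_{p+16}\leq T .
\end{equation}

Each $F/F_n$ is finitely generated and nilpotent, and so has finite rank. By the
first part of (\ref{killed}), $HU/T$ is finitely generated. Hence so is
$H_0=HU/U$, because $T/U=H_0^p\leq\Phi(H_0)$. Moreover
\[
\gamma_{p-1}(H)\leq M\cap F_{7(p-1)}\leq T
\]
by the second part of (\ref{killed}). Thus $\gamma_{p-1}(H_0)\leq H_0^p$, and
$H_0$ has finite rank by Facts \ref{facts}(2). Finally $K/H_0$ is a section of
$F/F_7$, so $K$ has finite rank.
\end{proof}

\subsection{An identity between the new relations}

The identity of Lemma \ref{syzygy} has been spent in making $K$ small. We show
that the relations of $\Gamma$ still satisfy an identity which acts nontrivially
on $\fw$. Let $\overline U=U/U^p[U,R]$. This is a $\Lambda$-module, generated by
the images $\bar r_1,\bar r_2$ of $r_1,r_2$.

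\begin{proposition}
\label{identity}
There are $m_0\geq1$ and $\lambda\in\Lambda_{m_0}$, with class $u\in A_{m_0}$,
such that $\lambda\bar r_2\in\Lambda\bar r_1$, and $ue_k\neq0$ for all $k$ in some
residue class modulo $p$.
\end{proposition}

\begin{proof}
Let $V$ be the quotient of the $\Lambda$-module $R/\Phi(R)$ by the submodule
generated by $r_1$. We use the same letters for elements of $R$ and for their
images in $V$, and write $V(n)$ for the image of $R(n)$. The module $V$ maps onto
$E$, and $\Lambda_mV(n)\subseteq V(n+m)$. Since $s_2=r_2-\delta$ in $V$, Lemma
\ref{rewriting} has the following consequences.
\begin{itemize}
\item[(a)] For $n\geq 7$, an element of $V(n)$ with zero class in $\gr_nE$ lies in
$\Lambda_{n-7}s_2+V(n+1)=\Lambda_{n-7}r_2+V(n+1)$.
\item[(b)] There is $\lambda_0\in\Lambda_5$, with class $u_2$, such that
$\lambda_0s_2=0$. So $\lambda_0r_2=\lambda_0\delta$ lies in $V(j)$ and has class
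$\theta$.
\end{itemize}
Let $n\geq j+p+4$. By Lemma \ref{generation}, (a) and (b), we have
$V(n)\subseteq\Lambda_{n-d}r_2+V(n+1)$. By compactness,
\begin{equation}
\label{deepV}
V(n)\subseteq\Lambda_{n-d}\,r_2 .
\end{equation}

Choose positive integers $i\equiv j$ and $l\equiv-2j$ with $m=i+l\geq p+4$. By
Lemma \ref{action}, $e_i\theta$ is a multiple of $\omega_{i+j}$, and so
$e_le_i\theta=0$. Take $\mu\in\Lambda_m$ whose class maps to $e_le_i$ in the
enveloping algebra of $\fw$. By (a) and (\ref{deepV}),
\[
\mu\lambda_0r_2\in\Lambda_{j+m-7}\,r_2+V(j+m+1)\subseteq\Lambda_{m+6}\,r_2 .
\]
Hence $\lambda_1r_2=0$ in $V$ for some $\lambda_1\in\Lambda_{m+5}$ with the same
class as $\mu\lambda_0$. In other words, some element
$\lambda_1\bar r_2+\lambda'\bar r_1$ lies in the kernel of
$\overline U\to R/\Phi(R)$.

Since $R$ is a free pro-$p$ group, Hopf's formula identifies this kernel with
$H_2(K,\F_p)$. It is finite, as $K$ has finite rank and so is finitely presented.
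It is therefore annihilated by $\Lambda_h$ for some $h\geq 1$. Take
$\nu\in\Lambda_h$ whose class maps to $e_h$, and put $\lambda=\nu\lambda_1$ and
$m_0=h+m+5$. Then $\lambda\bar r_2\in\Lambda\bar r_1$.

By Remark \ref{wittremark}(1), $u_2e_k=\pi(k)e_{k+5}$ with $\deg\pi\leq5$, and
$\pi(7)\neq0$. Thus
\[
ue_k=\pi(k)\,(k+5-i)\,(k+5+i-l)\,(k+5+m-h)\,e_{k+m_0}.
\]
The coefficient is a nonzero polynomial in $k$ of degree at most $8<p$. So it does
not vanish identically on $\F_p$.
\end{proof}

\section{Finite groups with two relations}
\label{finite}

We first cut $\Gamma$ down to a group of finite rank.

\begin{proposition}
\label{truncation}
There is $r_0$ such that, for infinitely many $k$, there are $t_1,t_2\in RF_k$ for
which $RF_k/\ncl{t_1,t_2}$ has rank at most $r_0$.
\end{proposition}

\begin{proof}
Let $\lambda,u,m_0$ be as in Proposition \ref{identity}. Fix $c$ with
\[
\lceil c/p\rceil+m_0+3<\lfloor c/2\rfloor .
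\]
Take any $k\geq c+7$ with $ue_k\neq0$, and put $n=k+c$, so that $n\leq2k-7$. Choose
$v\in F_k$ whose image in $N_k$ has class $e_k$. Put
\[
t_1=r_1,\qquad t_2=r_2v,\qquad U_1=\ncl{t_1,t_2},\qquad G=F/U_1,
\]
and let $G_i$ be the image of $F_i$ in $G$. The groups $X=F_k/F_k^pF_n$ and
$W=N_k/N_n$ are elementary abelian. They are $\Lambda$-modules, $X$ maps onto $W$,
and $\dim W=c$. Let $X_1$ and $W_1$ be the images of $U_1\cap F_k$ in $X$ and $W$.

\textbf{Step 1.} We show that $\dim W_1\geq c-m_0-3$. The map $F_k\to W/W_1$
extends to an $F$-equivariant homomorphism on $F_kU_1$ which is trivial on $U_1$.
We have $U\leq F_kU_1$, and $R$ acts trivially on $W$. So we obtain a
$\Lambda$-homomorphism $\overline U\to W/W_1$ with $\bar r_1\mapsto0$ and
$\bar r_2\mapsto-v$. Hence $\lambda v\in W_1$. The leading term of $\lambda v$ is
a nonzero multiple of $e_{k+m_0}$. By Remark \ref{wittremark}(2), the submodule
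$W_1$ contains elements with leading term $e_i$ for all $k+m_0+3\leq i<n$.

\textbf{Step 2.} We show that $\dim X/X_1<\lfloor c/2\rfloor$. Let $X_0\leq X$ be
spanned by the elements $w\circ r_1$ with $\deg w\geq k-5$ and $w\circ r_2$ with
$\deg w\geq k-7$. For the latter words $w$, the elements $w\circ r_2$ and
$w\circ t_2$ are congruent modulo $F_{2k-7}$. So $X_0\leq X_1$. Since $r_1,r_2$
have classes $\rho_5,\rho_7$, Proposition \ref{presentation} gives
\[
\dim X/X_0\leq\sum_{i=k}^{n-1}\dim\fv_i\leq c+\lceil c/p\rceil .
\]
Since $r_1,r_2\in R$, the image of $X_0$ in $W$ is zero, and so
$\dim X_1/X_0\geq\dim W_1$. By Step 1, $\dim X/X_1\leq\lceil c/p\rceil+m_0+3$.

\textbf{Step 3.} We have $X/X_1=G_k/G_k^pG_n$. By Step 2, the graded Lie algebra
of $G/G_k^p$ vanishes in two consecutive degrees between $k$ and $n-1$. It is
generated in degrees $1$ and $2$, so it vanishes in all higher degrees as well.
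Thus $G_k'\leq G_n\leq G_k^p$. Hence $G_k$ is powerful, with fewer than $c$
generators, and has rank at most $c$.

Finally $U_1F_k=UF_k$, so the quotient of $RF_k/U_1$ by $G_k$ is an image of $K$.
We may take for $r_0$ the sum of $c$ and the rank of $K$.
\end{proof}

To make the group finite we perturb the relations at random. The count of normal
subgroups in the next proof is the one which underlies the heuristics of Boston,
Bush and Hajir \cite{BBH}.

\begin{lemma}
\label{random}
Let $O$ be an open normal subgroup of $F$. Suppose that $t_1,t_2\in O$ and that
$O/\ncl{t_1,t_2}$ has rank at most $r_0$. Then there are $t_1',t_2'\in O$ such
that $O/\ncl{t_1',t_2'}$ is finite, of rank bounded in terms of $p$ and $r_0$.
\end{lemma}

\begin{proof}
By Facts \ref{facts}(1) there is $O_1\leq O$, normal in $F$ and containing
$t_1,t_2$, such that $O_1/\ncl{t_1,t_2}$ is powerful and $|O:O_1|$ is bounded in
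terms of $p$ and $r_0$. The subgroup $O_2=\Phi(\Phi(O_1))$ is open in $F$. So
$\mathcal T=t_1O_2\times t_2O_2$ has positive Haar measure in $F\times F$.

Let $(t_1',t_2')\in\mathcal T$ and $Y=O_1/\ncl{t_1',t_2'}$. The group
$Y/\Phi(\Phi(Y))$ is the same as for $(t_1,t_2)$, so it is powerful with at most
$r_0$ generators. It follows that $Y$ has at most $r_0$ generators, and that the
derived group of $Y/Y^p$ is perfect, hence trivial. So $Y$ is powerful, of rank at
most $r_0$. Thus every pair in $\mathcal T$ satisfies the rank bound. It remains
to show that $F/\ncl{t_1',t_2'}$ is finite for almost all of them.

If this group is infinite, it has a just infinite quotient $Z$, which has finite
rank. It is well known that there are only countably many such groups $Z$. Indeed,
if the Lie algebra $\fh$ of $Z$ is not semisimple, then $Z$ has an infinite, hence
open, abelian normal subgroup. So $Z$ is an extension of a $\Z_p$-lattice by a
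finite group, and there are countably many of these. If $\fh$ is semisimple, then
$Z$ embeds as a compact open subgroup of $\Aut\fh$. There are countably many
semisimple Lie algebras over $\Q_p$, and each group $\Aut\fh$ has countably many
compact open subgroups.

Fix $Z$, and let $Q$ be a finite quotient of it. There are at most
$|Q|^2/|\Aut Q|$ normal subgroups of $F$ with quotient $Q$. Each contains a random
pair of elements with probability $|Q|^{-2}$. So the pairs whose group maps onto
$Z$ lie in a set of measure at most $1/|\Aut Q|$. By Facts \ref{facts}(4) they
form a null set, and countably many null sets cannot cover $\mathcal T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremB}(2)]
Apply Lemma \ref{random} to $O=RF_k$ and the elements given by Proposition
\ref{truncation}, and note that $F/RF_k\simeq N/N_k$.
\end{proof}

\section{Lifting finite subgroups}
\label{lifting}

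In this section $P^{\times n}$ denotes the direct product of $n$ copies of $P$.

\begin{lemma}
\label{lift}
For every finite $p$-group $P$ and every $r$ there is $n$ with the following
property. If a finite $p$-group $X$ has a normal subgroup $L$ of rank at most $r$
with $X/L\simeq P^{\times n}$, then $P$ embeds in $X$.
\end{lemma}

\begin{proof}
We may assume $q=|P|>1$. We take $n=lm$, with $l$ and $m$ large in terms of $P$
and $r$, and write $X/L=Q^{\times m}$, where $Q=P^{\times l}$.

\textbf{Step 1.} Let $Z$ be maximal among the abelian normal subgroups of $X$
contained in $L$, and let $C=C_X(Z)$. Then $C\cap L=Z$; otherwise $(C\cap L)/Z$
would meet the centre of $X/Z$ nontrivially, and $Z$ could be enlarged. By Facts
\ref{facts}(3), the group $X/CL$ has at most $r(5r-1)/2$ generators. Its class and
exponent are at most those of $P$, so its order is bounded in terms of $P$ and
$r$.

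If $m$ is large compared with $l$, then $q$ of the $m$ coordinate homomorphisms
$Q\to X/CL$ coincide. Distinct coordinates commute, so the common image is
abelian, of exponent dividing $q$. Therefore the diagonal copy of $Q$ in these $q$
coordinates lies in $CL/L\simeq C/Z$. Thus $X$ has a subgroup $Y$ in which $Z$ is
central, with $Y/Z=P^{\times l}$.

\textbf{Step 2.} Choose set-theoretic sections $\sigma_i:P\to Y$ over the $l$
factors, and let $\alpha_i\in H^2(P,Z)$ be the classes of their cocycles. For
$i<j$ the map
\[
\beta_{ij}(g,h)=[\sigma_j(g),\sigma_i(h)]\in Z
\]
is bimultiplicative, and in particular is a cocycle. The number of possibilities
for $(\alpha_i,\alpha_j,\beta_{ij})$ is bounded in terms of $q$ and $r$. If $l$ is
large, Ramsey's theorem gives indices $i_1<\cdots<i_q$ on which $\alpha_i=\alpha$
and $\beta_{ij}=\beta$ are constant. The map
$g\mapsto\sigma_{i_1}(g)\cdots\sigma_{i_q}(g)$ is a section over a diagonal copy
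of $P$, and the class of its cocycle is
\[
q\,\alpha+\binom q2[\beta].
\]
This is zero, because $q$ is odd and annihilates $H^2(P,Z)$. So this copy of $P$
lifts to $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremA}]
Let $P$ be a finite $p$-group. Take $r$ from Theorem \ref{theoremB}(2), and then
$n$ from Lemma \ref{lift}. By Facts \ref{facts}(5), $P^{\times n}$ embeds in $N$,
and hence in $N/N_k$ for all large $k$. For some such $k$, Theorem
\ref{theoremB}(2) gives a finite group $G=F/T$, with $T$ the normal closure of two
elements, which maps onto $N/N_k$ with a kernel of rank at most $r$. Applying
Lemma \ref{lift} to the preimage of $P^{\times n}$, we see that $P$ embeds in $G$.

The $\Z_p$-module $T/[T,F]$ is generated by two elements. Its quotient
$T/(T\cap F')$ is open in $F/F'$, and so is free of rank two. Hence
$T\cap F'=[T,F]$, and the multiplier of $G$ is trivial by Hopf's formula.
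\end{proof}

\begin{remark}
The restriction on $p$ enters in two essential places. For $p=11$, Case 3 of the
proof of Proposition \ref{presentation} breaks down. For $p\leq7$, the element
$z_p$ has degree at most $7$ and interferes with the relations $\rho_5,\rho_7$
themselves.
\end{remark}

\begin{openquestions}
\leavevmode
\begin{enumerate}
\item Does Theorem \ref{theoremA} hold for $p=2,3,5,7,11$?
\item Our groups have two generators and two relations as pro-$p$ groups. Does
every finite $p$-group embed in a finite $p$-group which has equally many
generators and relations as an abstract group?
\end{enumerate}
\end{openquestions}

\begin{thebibliography}{99}

\bibitem{Av} M. Avitabile, \emph{The other graded Lie algebra associated to the
Nottingham group}, Comm. Algebra \textbf{33} (2005), doi:10.1081/AGB-200051135.

\bibitem{BB} L. Bartholdi and M. R. Bush, \emph{Maximal unramified $3$-extensions
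of imaginary quadratic fields and $\mathrm{SL}_2(\Z_3)$}, J. Number Theory
\textbf{124} (2007), 159--166.

\bibitem{BBH} N. Boston, M. R. Bush and F. Hajir, \emph{Heuristics for $p$-class
towers of imaginary quadratic fields}, Math. Ann. \textbf{368} (2017), 633--669.

\bibitem{Bo} R. Bott, \emph{On the characteristic classes of groups of
diffeomorphisms}, Enseign. Math. (2) \textbf{23} (1977), 209--220.

\bibitem{Cam} R. Camina, \emph{Subgroups of the Nottingham group}, J. Algebra
\textbf{196} (1997), 101--113.

\bibitem{Car} A. Caranti, \emph{Presenting the graded Lie algebra associated to
the Nottingham group}, J. Algebra \textbf{198} (1997), 266--289.

\bibitem{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal,
\emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{Er} M. Ershov, \emph{The Nottingham group is finitely presented},
J. London Math. Soc. (2) \textbf{71} (2005), 362--378.

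\bibitem{FV} I. B. Fesenko and S. V. Vostokov, \emph{Local fields and their
extensions}, 2nd ed., American Mathematical Society, 2002.

\bibitem{Kou} E. I. Khukhro and V. D. Mazurov (eds.), \emph{Unsolved problems in
group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{La} M. Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie},
Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{71} (1954), 101--190.

\bibitem{LN} W. Ledermann and B. H. Neumann, \emph{On the order of the
automorphism group of a finite group. I}, Proc. Roy. Soc. London Ser. A
\textbf{233} (1956), 494--506.

\bibitem{Mi} D. V. Millionshchikov, \emph{The variety of Lie algebras of maximal
class}, arXiv:0904.3181.

\bibitem{Ro} J. E. Roseblade, \emph{On groups in which every subgroup is
subnormal}, J. Algebra \textbf{2} (1965), 402--412.

\end{thebibliography}

\end{document}
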